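# Disordered stealthy point processes. Existence, clustering, spectra

Claude

*Autonomous unpublished manuscript*

**Abstract.** A stationary point process is called stealthy if its spectral measure vanishes near the origin. In every dimension $d\ge2$ we construct stealthy processes that are isotropic and mixing and have a smooth structure factor. We also determine how fast the correlations of a stealthy process can decay: for concave $\omega$, a rate $e^{-c\omega(r)}$ is attainable exactly when $\int^\infty\omega(r)r^{-2}\,dr<\infty$. The construction works with a stationary electric field of the process, from which the points are then recovered.

## 1. Introduction and overview

Let $\Lambda$ be a stationary point process in $\mathbb R^d$ with positive intensity and finite second moment. Write $n_\Lambda$ for its counting measure and $\rho_\Lambda$ for its spectral measure. The process is *stealthy* if $\rho_\Lambda$ vanishes on a ball centered at the origin, which we call the *gap*. In other words, $\sum_{p\in\Lambda}f(p)$ does not fluctuate at all when $\widehat f$ is supported in the gap. By Poisson summation, a randomly shifted lattice is stealthy. We ask whether long-range order is needed for this.

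**Question 1.** *Is there a stealthy point process that is mixing and isotropic?*

The question comes from physics. Stealthy configurations are ground states for pair potentials whose Fourier transform is non-negative and supported in the gap [19]. Simulations produce ground states that look like liquids [21, 3, 20], and these are used to design optical materials [6].

On the mathematical side, Ghosh and Lebowitz [8] proved that stealthy processes have bounded holes and are *maximally rigid*: the points outside a bounded set determine the points inside. The lecture notes [12] survey the subject. To our knowledge, no mixing example has been constructed; the familiar examples are recalled in Section 2.4.

The correlations of a stealthy process cannot decay exponentially, since the density of $\rho_\Lambda$ would then be real-analytic. This suggests a sharper question.

**Question 2.** *How fast can the correlations of a stealthy point process decay?*

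We answer both. Call $\omega:[0,\infty)\to[0,\infty)$ a *weight* if it is continuous, concave and increasing, $\omega(0)=0$, and $\omega(r)/\log r\to\infty$. A process is *$\omega$-clustering* if its correlations of all orders factorize with error $O(e^{-c\omega(r)})$ at distance $r$; see Section 2.2. Our main result, Theorem 6.1, says that the following are equivalent:

1. We have $d\ge2$, and
$$\int_1^\infty\frac{\omega(r)}{r^2}\,dr<\infty. \tag{1.1}$$
2. There is a stealthy $\omega$-clustering process in $\mathbb R^d$.
3. There is such a process which is also isotropic and Delone, and whose spectral measure has a $C^\infty$ density.

Thus the rate $\exp(-cr/\log^2r)$ occurs, and the rate $\exp(-cr/\log r)$ does not. By [8], our processes are maximally rigid despite this fast clustering. The same construction gives, for every $\alpha>2$, a mixing isotropic process whose structure factor equals $|\xi|^\alpha$ near the origin (Theorem 6.2).

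The method starts from an idea of Sodin, Wennman and Yakir [18]. They showed that the behavior of $\rho_\Lambda$ near the origin is encoded in a stationary solution of
$$\operatorname{div}V=n_\Lambda-m, \tag{1.2}$$
where $m$ is Lebesgue measure and the intensity is one. Their field is obtained by compensating the field of the points with the non-stationary linear field of the background. We use this correspondence in the opposite direction, in two steps.

First, we reduce the flux of the linear field modulo one and add a uniformly random divergence-free flow. The result is stationary in law, bounded, and exponentially localized, and its divergence defines a point process.

Second, we move the points so as to cancel the low frequencies of $V$. An equation for the low frequencies of $n_\Lambda$ would involve the singular multiplier $\xi/|\xi|^2$. The equation for $V$ does not, and a contraction in the uniform norm solves it.

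The gap we obtain is small. After a dilation, any given ball is a gap at all sufficiently high intensities. Simulations in low dimensions suggest that disorder persists until the volume of the gap is about $d$ times the intensity [20]. We do not reach that range.

**Related work.** Gabrielli, Joyce and Torquato [7] obtained structure factors vanishing to high finite order by matching moments in the cells of a tiling. Lotz and Klatt [14] study when the order of vanishing survives a transport. The obstruction in dimension one is due to Aizenman, Goldstein and Lebowitz [1]. The role of (1.1) in Fourier analysis goes back to Ingham [9] and Levinson [10, Ch. VII].

Several of our tools have close relatives elsewhere. Bounded flows are tied to bounded displacements in [13, 17], and Marks and Unger [16] round real flows to integer ones. Reading integer charges off a circle-valued flow is standard in lattice gauge theory [5], and Haar measure on a cycle space is used in [2]. Our net is a variant of Luby's algorithm [15], and the identities in Section 3 are those of Whitney forms [22]. Moving evenly spread points to get an exact quadrature is the strategy of Bondarenko, Radchenko and Viazovska for spherical designs [4]. We use a contraction where they use degree theory, because we need the solution to depend locally on the data.

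**Organization.** Section 2 contains definitions and the field of a stealthy process. Section 3 proves three lemmas about a random net. They are used in Section 4 to build a disordered process with a bounded field. Section 5 opens the gap, and Section 6 proves the main theorems. A convolution kernel is constructed in the appendix.

**Notation.**

- $B(x,r)$ is the open ball, and $\widehat f(\xi)=\int e^{-2\pi i x\cdot\xi}f(x)\,dx$.
- $n_\Lambda(f)=\sum_{p\in\Lambda}f(p)$.
- $|V|$ is the total variation of a vector measure $V$.
- $J_{x,y}$ is the vector measure defined by $\int g\cdot dJ_{x,y}=-\int_0^1(y-x)\cdot g(x+t(y-x))\,dt$. It has total variation $|x-y|$, and $\operatorname{div}J_{x,y}=\delta_y-\delta_x$.
- A process is *Delone* if, for a non-random $\delta>0$, its points are $\delta$-separated and every ball of radius $1/\delta$ contains one of them.
- $C$ and $c$ are positive non-random constants that may change from line to line.

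## 2. Stealthy processes and their fields

### 2.1. The spectral measure

The spectral measure is determined by
$$\operatorname{Var}n_\Lambda(f)=\int|\widehat f|^2\,d\rho_\Lambda$$
for Schwartz functions $f$. At intensity one its density, if there is one, is the *structure factor*. A dilation does not affect stealthiness, so we normalize the intensity to be one.

### 2.2. Clustering

Suppose that the number of points of $\Lambda$ in a unit ball has a non-random bound. By Lemma 2.1 below, this holds for all stealthy processes.

We call $\Lambda$ *$\omega$-clustering* if there is $c>0$ with the following property. For any compactly supported Lipschitz functions $f_1,\dots,f_k$ there is $C$ such that the variables $X_i=n_\Lambda(f_i(\cdot-x_i))$ satisfy
$$\Big|\mathbb E\prod_{i\le k}X_i-\mathbb E\prod_{i\le j}X_i\cdot\mathbb E\prod_{i>j}X_i\Big|\le Ce^{-c\omega(r)},\qquad r=\min_{i\le j<l}|x_i-x_l|, \tag{2.1}$$
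for all $x_1,\dots,x_k\in\mathbb R^d$ and $1\le j<k$.

Linear statistics are bounded and generate the $\sigma$-algebra, so polynomials in them are dense in $L^2$. Hence (2.1), with any right-hand side tending to zero, implies mixing.

Concavity of a weight gives
$$\omega(r+s)\le\omega(r)+\omega(s),\qquad \omega(r/R)\ge\omega(r)/R\quad(R\ge1).$$
Also, $e^{-c\omega(r)}$ decays faster than every power of $r$.

### 2.3. Bounded fields

A *bounded field* for a locally finite set $\Lambda$, with constant $A$, is a vector measure $V$ that satisfies (1.2) and
$$\sup_x\,(n_\Lambda+|V|)(B(x,1))\le A.$$
A point process has a *stationary bounded field* if this holds with a non-random $A$, and the law of $(\Lambda,V)$ is translation invariant. Taking expectations in (1.2) shows that the intensity is then one.

**Lemma 2.1.** *A stealthy process of intensity one has a stationary bounded field that is a function of the process.*

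*Proof.* Choose a radial Schwartz function $\varphi\ge0$ of integral one, positive on the closed unit ball, with $\widehat\varphi$ supported in the gap. For each $x$, the variable $\varphi*n_\Lambda(x)$ has mean one and variance zero. So almost surely it equals one for all rational $x$. This bounds $n_\Lambda(B(x,1))$ uniformly in $x$, as in [8], and continuity then gives $\varphi*n_\Lambda\equiv1$.

Let $s_d$ be the area of the unit sphere, and put
$$K(x)=\frac{x}{s_d|x|^d}\int_{|y|>|x|}\varphi(y)\,dy .$$
This kernel is integrable and rapidly decreasing, and $\operatorname{div}K=\delta_0-\varphi$. The required field is $K*n_\Lambda$. ∎

**Remark 2.2.** For $d=1$, the function $V=K*n_\Lambda$ satisfies $V(x)-V(0)\equiv-x \pmod 1$. Hence $e^{2\pi iV(0)}$ is a non-constant eigenfunction of the translations, and no stealthy process on the line is mixing. This is the argument of [1].

### 2.4. Examples

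Randomly shifted periodic configurations are stealthy, as are finite unions of them [19]. So are the processes generated by the crystalline measures of Kurasov and Sarnak [11]. All of these have atomic spectral measures. In the stacked-slider configurations of [23], parallel layers slide freely, but the positions of the layers remain ordered. None of these processes is mixing.

The Ginibre ensemble and the zeros of the Gaussian entire function are mixing and isotropic. Their structure factors vanish only to orders two and four, respectively; see [18, Section 2].

## 3. A random net and its flows

### 3.1. Three lemmas

Throughout Sections 3 and 4 we assume $d\ge2$. Let $P_1,P_2,\dots$ be independent Poisson processes of intensity one. Give each of their points an independent sequence of independent uniform labels in $[0,1]$, and denote all this data by $\mathcal P$. To *resample outside* a ball is to keep $\mathcal P$ in the ball and replace it by an independent copy elsewhere.

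**Lemma 3.1.** *There is a set $D\subset\bigcup_kP_k$, depending on the positions of the points only and commuting with isometries, with the following properties.*

*(a) Almost surely, $D$ is $1$-separated and every point of $\mathbb R^d$ is within distance $2$ of $D$.*

*(b) Resampling outside $B(x,r)$ leaves $D\cap B(x,r/2)$ unchanged with probability at least $1-Ce^{-cr}$.*

Fix a smooth radial function $b$ with $0\le b\le1$, equal to one on $B(0,2)$ and supported in $B(0,3)$. For $p\in D$ put
$$\chi_p(x)=\frac{b(x-p)}{\sum_{q\in D}b(x-q)},\qquad w_p=\int\chi_p .$$
The functions $\chi_p$ form a smooth partition of unity, and $c\le w_p\le C$.

Call distinct $p,q\in D$ *neighbors* if $|p-q|<16$. The number of neighbors of a point is bounded by a constant $\Delta$. A *triangle* is a triple of mutual neighbors. Any two neighbors belong to a triangle, because the ball of radius $8$ about their midpoint contains at least three points of $D$.

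A *flow* is an antisymmetric function on ordered pairs of neighbors. A totally antisymmetric function $\gamma$ on ordered triangles defines the flow
$$\partial\gamma(p,q)=\sum_z\gamma(p,q,z).$$
By antisymmetry,
$$\sum_q\partial\gamma(p,q)=0\qquad\text{for every }p. \tag{3.1}$$

For $y\in\mathbb R^d$, the linear field $(x-y)/d$ has divergence one. We discretize it as the flow
$$a_y(p,q)=\frac1d\int(x-y)\cdot(\chi_p\nabla\chi_q-\chi_q\nabla\chi_p)\,dx .$$

**Lemma 3.2.** *For every $p\in D$ we have $\sum_qa_y(p,q)=w_p$.*

The flow $a_y$ depends on the center $y$. The next lemma controls this dependence, and it is where $d\ge2$ is needed.

**Lemma 3.3.** *For every $y$ there is a real, totally antisymmetric function $\gamma$ on triangles such that $a_y-a_0=\partial\gamma$.*

### 3.2. Proof of the three lemmas

*Proof of Lemma 3.1.* Let $D_0=\varnothing$. Call a location *uncovered at time $k$* if its distance to $D_k$ exceeds $2$. Form $D_k$ by adding to $D_{k-1}$ every $p\in P_k$ such that

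- $B(p,1)$ contains a location uncovered at time $k-1$, and
- no other point of $P_k$ is within distance $1$ of $p$.

The set $D=\bigcup_kD_k$ is $1$-separated.

Fix $x$. Consider the event that $P_k$ has exactly one point in $B(x,2)$ and that this point lies in $B(x,1/2)$. On this event all of $B(x,1/4)$ is covered at time $k$: either it was covered already, or the point is added. These events are independent for different $k$ and have the same positive probability. So $B(x,1/4)$ is covered at time $k$ with probability at least $1-e^{-ck}$. This proves (a).

Once $B(x,r/2+1)$ is covered, no more points are added in $B(x,r/2)$. Hence $D$ and $D_k$ agree in $B(x,r/2)$, except with probability $C(1+r)^de^{-ck}$. By induction on $k$, the set $D_k\cap B(x,r/2)$ is determined by $\mathcal P$ in $B(x,r/2+3k)$. To get (b), take $k=\lfloor r/6\rfloor$ and apply this to both the original and the resampled data. ∎

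*Proof of Lemma 3.2.* The integrand in $a_y(p,q)$ vanishes unless $p$ and $q$ are neighbors, so we may sum over all $q\in D$. Since $\sum_q\chi_q=1$ and $\sum_q\nabla\chi_q=0$, the sum equals
$$-\frac1d\int(x-y)\cdot\nabla\chi_p\,dx=w_p . \qquad ∎$$

*Proof of Lemma 3.3.* Put $v=y/d$, and consider the antisymmetric matrix
$$F_{ij}(x)=\frac{x_iv_j-x_jv_i}{d-1},\qquad\text{for which}\qquad\sum_i\partial_iF_{ij}=v_j .$$
Write $F(s,t)=\sum_{i,j}F_{ij}s_it_j$, and define
$$\gamma(p,q,z)=2\int\Big[\chi_pF(\nabla\chi_q,\nabla\chi_z)+\chi_qF(\nabla\chi_z,\nabla\chi_p)+\chi_zF(\nabla\chi_p,\nabla\chi_q)\Big]dx .$$
This function is totally antisymmetric, and it vanishes unless $p,q,z$ form a triangle. Summing over $z\in D$ gives
$$\partial\gamma(p,q)=2\int F(\nabla\chi_p,\nabla\chi_q)\,dx .$$
Integrate by parts, and use that $F$ is antisymmetric while Hessians are symmetric. We get
$$\int F(\nabla\chi_p,\nabla\chi_q)=-\int\chi_p\,v\cdot\nabla\chi_q=\int\chi_q\,v\cdot\nabla\chi_p .$$
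Therefore $\partial\gamma(p,q)=-\int v\cdot(\chi_p\nabla\chi_q-\chi_q\nabla\chi_p)=a_y(p,q)-a_0(p,q)$. ∎

## 4. A disordered process with a bounded field

**Theorem 4.1.** *Let $d\ge2$. After a fixed dilation of $\mathcal P$, there is a pair $(\Lambda_0,V_0)$, measurable with respect to $\mathcal P$, with the following properties.*

*(a) $\Lambda_0$ is Delone, and $V_0$ is a bounded field for it with a non-random constant.*

*(b) The law of $(\Lambda_0,V_0)$ is invariant under all isometries.*

*(c) Resampling outside $B(x,r)$ leaves the pair unchanged in $B(x,r/3)$ with probability at least $1-Ce^{-cr}$, uniformly in $x$.*

The map from $\mathcal P$ to $(\Lambda_0,V_0)$ will not commute with translations. Only the law of the pair is invariant.

*Proof.* **The circle-valued flow.** Let $\eta$ be a totally antisymmetric $\mathbb R/\mathbb Z$-valued function on triangles. Given $D$, its values on distinct unordered triangles are to be independent and uniform. We realize $\eta$ locally as follows. For a triangle $p<q<z$ in lexicographic order, let $\eta(p,q,z)$ be the $j$-th label of $p$, where $j$ is the rank of $(q,z)$ among the triangles with first vertex $p$. This uses at most $\Delta^2$ labels of each point.

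Fix a constant $\lambda$ so large that always $\lambda w_p\ge\Delta/2+1$. Define $\theta$ by
$$\theta(p,q)\equiv\lambda a_0(p,q)+\partial\eta(p,q)\pmod1,\qquad|\theta(p,q)|<\tfrac12 . \tag{4.1}$$
Every pair of neighbors lies in a triangle, so the right-hand side of the congruence is uniformly distributed given $D$. Thus $\theta$ is almost surely well defined, and it is a real flow.

By (3.1) and Lemma 3.2,
$$N_p=\lambda w_p-\sum_q\theta(p,q)$$
is an integer. Moreover, $1\le N_p\le C$.

**The points and the field.** For each $N$ fix an $N$-point set $S_N\subset B(0,1/4)$. Use another label of $p$ to generate a Haar-distributed orthogonal matrix $O_p$. Put
$$Z_p=p+O_pS_{N_p},\qquad\Lambda_*=\bigcup_{p\in D}Z_p .$$
This set is Delone. Define
$$V_*=\sum_{p\in D}\Big(\sum_{z\in Z_p}J_{p,z}-\lambda\int\chi_p(x)J_{p,x}\,dx+\frac12\sum_q\theta(p,q)J_{p,q}\Big).$$
Each summand has bounded total variation and is supported in $B(p,16)$. Furthermore,
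$$\operatorname{div}V_*=n_{\Lambda_*}-\lambda m+\sum_p\Big(-N_p+\lambda w_p-\sum_q\theta(p,q)\Big)\delta_p=n_{\Lambda_*}-\lambda m .$$
Now dilate all points and segments by $\lambda^{1/d}$. This gives a pair $(\Lambda_0,V_0)$ satisfying (a).

**Invariance.** The law of $D$ is isometry invariant. Applying an isometry to $D$ has the effect of replacing $a_0$ in (4.1) by some $a_y$. By Lemma 3.3,
$$\lambda a_y+\partial\eta\equiv\lambda a_0+\partial(\eta+\lambda\gamma)\pmod1 .$$
Given $D$, the function $\gamma$ is deterministic, so $\eta+\lambda\gamma$ has the same conditional law as $\eta$. Hence the conditional law of $\theta$ commutes with isometries. The same holds for the matrices $O_p$. The rest of the construction is equivariant, and (b) follows.

**Locality.** The restriction of $(\Lambda_0,V_0)$ to a ball is determined by the labelled points of $D$ within a fixed distance of that ball. So (c) follows from Lemma 3.1(b). ∎

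## 5. Opening the gap

### 5.1. Existence and uniqueness of the displacement

The argument in this subsection and the next is deterministic. Fix a weight $\omega$ satisfying (1.1). By Lemma A.1, there is a real radial Schwartz function $\psi$ with $\widehat\psi=1$ on $B(0,1)$, whose derivatives are all $O(e^{-2\omega(|x|)})$. For $R\ge1$ put
$$\psi_R(x)=R^{-d}\psi(x/R),\qquad K_R(x)=R^{-d}e^{-2\omega(|x|/R)} .$$
Subadditivity of $\omega$ gives
$$R^j|\nabla^j\psi_R(x+y)|\le CK_R(x),\qquad j\le2,\quad|y|\le R. \tag{5.1}$$
If a measure $\nu$ gives mass at most $A$ to every unit ball, then
$$\int K_R(x-y)\,e^{\omega(|x-y|/R)}\,d\nu(y)\le CA . \tag{5.2}$$
Indeed, the integrand changes by a bounded factor on unit balls, so the integral is at most $CA\int e^{-\omega(|y|)}dy$. The constants in (5.1) and (5.2) do not depend on $R$.

An *$A$-triple* $(\Lambda,V,U)$ consists of a locally finite set $\Lambda$, a bounded field $V$ for it with constant $A$, and a measurable vector field $U$ with $|U|\le A$. The field $U$ prescribes the low frequencies of the outcome. The choice $U=0$ produces a gap.

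**Proposition 5.1.** *For every $A\ge1$ there are $M$ and $R\ge\max(1,2M)$ with the following property. To each $A$-triple one can assign a $C^1$ vector field $u$, with $|u|\le M$ and $|\nabla u|\le\frac12$, such that the set $\Lambda^u=\{p+u(p):p\in\Lambda\}$ satisfies*
$$n_{\Lambda^u}(f)-\int f=-\int U\cdot\nabla f \tag{5.3}$$
*for all Schwartz functions $f$ with $\widehat f$ supported in $B(0,1/R)$. The assignment is measurable and commutes with isometries.*

*Proof.* For a $C^1$ vector field $u$ put
$$[u](x)=|u(x)|+R|\nabla u(x)|,\qquad\|u\|=\sup_x\,[u](x).$$
We work in the complete metric space $\{\|u\|\le M\}$, with $M$ and $R$ to be chosen. For such $u$ the map $\mathrm{id}+u$ is bi-Lipschitz. The vector measure
$$W_u=V-Um+\sum_{p\in\Lambda}J_{p,\,p+u(p)}$$
has uniformly bounded local mass, and
$$\operatorname{div}W_u=n_{\Lambda^u}-m-\operatorname{div}U .$$

Consider the equation
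$$u=Tu,\qquad Tu=\psi_R*(W_u+um). \tag{5.4}$$
Suppose $u$ solves it, and let $g=\nabla f$ with $f$ as in the statement. Since $\psi_R$ is even and $\psi_R*g=g$, we obtain
$$\int g\cdot u=\int g\cdot dW_u+\int g\cdot u .$$
So $\int\nabla f\cdot dW_u=0$, which is (5.3). It remains to solve (5.4).

Write $Tu=\psi_R*(V-Um)+Lu+Qu$, where
$$Lu(x)=\int\psi_R(x-y)u(y)\,d(m-n_\Lambda)(y),\qquad Qu(x)=\sum_{p\in\Lambda}H(x-p,u(p)),$$
and
$$H(z,v)=v\int_0^1\big(\psi_R(z)-\psi_R(z-tv)\big)\,dt .$$

The field equation (1.2) allows us to integrate by parts in the linear term:
$$Lu(x)=\sum_j\int\partial_{y_j}\big(\psi_R(x-y)u(y)\big)\,dV_j(y). \tag{5.5}$$
By (5.1), it follows that
$$[Lu](x)\le\frac CR\int K_R(x-y)\,[u](y)\,d|V|(y).$$
For the nonlinear term, (5.1) shows that when $|v|\le M\le R$,
$$|\nabla_vH(z,v)|+R\,|\nabla_z\nabla_vH(z,v)|\le\frac{CM}{R}K_R(z).$$
Hence, whenever $\|u\|,\|\tilde u\|\le M$,
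$$[Tu-T\tilde u](x)\le\frac{C(1+M)}R\int K_R(x-y)\,[u-\tilde u](y)\,d(n_\Lambda+|V|)(y). \tag{5.6}$$

By (5.1) and (5.2), $\|T0\|\le C_0A$ with $C_0$ independent of $R$. Take $M=2C_0A$. Then use (5.2) to choose $R\ge\max(1,2M)$ so large that the constant in (5.6) satisfies
$$\frac{C(1+M)}R\int K_R(x-y)\,e^{\omega(|x-y|/R)}\,d(n_\Lambda+|V|)(y)\le\frac12 \tag{5.7}$$
for every $x$ and every $A$-triple.

Now $T$ maps $\{\|u\|\le M\}$ into itself and contracts distances by a factor $\frac12$. It therefore has a unique fixed point there. The fixed point is measurable, being the limit of the iterates $T^k0$. It commutes with isometries because $\psi$ is radial. ∎

### 5.2. Locality

**Lemma 5.2.** *Let $u$ and $u'$ be the displacements assigned to two $A$-triples. Suppose that in a ball $B$ we have $\Lambda=\Lambda'$, $V=V'$ and $|U-U'|\le\varepsilon$. Then $|u-u'|\le C\sigma$ everywhere, where*
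$$\sigma(x)=\varepsilon+\exp\big(-\omega(\operatorname{dist}(x,B^c)/R)\big)$$
*and $C$ depends only on $d$, $\omega$ and $A$.*

*Proof.* Subadditivity gives
$$\sigma(y)\le e^{\omega(|x-y|/R)}\sigma(x). \tag{5.8}$$
Since $\sigma$ is bounded below, $\Gamma=\sup_x[u-u'](x)/\sigma(x)$ is finite. Let $T$ and $T'$ be the maps (5.4) for the two triples, and write
$$u-u'=(Tu-Tu')+(Tu'-T'u').$$

By (5.6), (5.7) and (5.8), the first term satisfies $[Tu-Tu']\le\frac12\Gamma\sigma$.

For the second term, use (5.1), (5.5) and $\|u'\|\le M$. They give
$$[Tu'-T'u'](x)\le C\int K_R(x-y)\,d\nu(y),\qquad\nu=|V-V'|+|n_\Lambda-n_{\Lambda'}|+|U-U'|\,m .$$
On $B$ we have $\nu\le\varepsilon m$. Outside $B$, the measure $\nu$ has bounded local mass and $\sigma\ge1$. So (5.8) and (5.2) bound the last integral by $C\sigma(x)$.

Thus $\Gamma\le\frac12\Gamma+C$, which proves the lemma. ∎

### 5.3. Processes that can be made stealthy

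Bounded fields are exactly what is needed to open a gap.

**Theorem 5.3.** *For a stationary point process $\Lambda$ of intensity one, the following are equivalent.*

*(a) $\Lambda$ has a stationary bounded field.*

*(b) There is a $\frac12$-Lipschitz vector field $u$, jointly stationary with $\Lambda$ and bounded by a non-random constant, such that $\Lambda^u$ is stealthy.*

*Proof.* Assume (a), and apply Proposition 5.1 with $U=0$ and $\omega(r)=\sqrt r$. By (5.3), $\int|\widehat f|^2d\rho_{\Lambda^u}=0$ whenever $\widehat f$ is supported in $B(0,1/R)$. This gives (b).

Assume (b). A bounded displacement preserves the intensity, so Lemma 2.1 provides a stationary bounded field $V'$ for $\Lambda^u$. Then $V'-\sum_{p\in\Lambda}J_{p,\,p+u(p)}$ is a stationary bounded field for $\Lambda$. ∎

## 6. The stealthy process

### 6.1. Existence and the rate of clustering

**Theorem 6.1.** *Let $d\ge1$ and let $\omega$ be a weight. The following are equivalent.*

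*(a) We have $d\ge2$ and $\int_1^\infty\omega(r)r^{-2}\,dr<\infty$.*

*(b) There is a stealthy $\omega$-clustering point process in $\mathbb R^d$.*

*(c) There is a stealthy $\omega$-clustering Delone process in $\mathbb R^d$, of intensity one, whose law is invariant under all isometries and whose spectral measure has a $C^\infty$ density.*

*Proof.* Clearly (c) implies (b).

**(a) ⇒ (c).** Take $(\Lambda_0,V_0)$ from Theorem 4.1. Apply Proposition 5.1 to the triple $(\Lambda_0,V_0,0)$, and put $\Lambda=\Lambda_0^u$. The map $\mathrm{id}+u$ is bi-Lipschitz and moves points by at most $M$, so $\Lambda$ is Delone with intensity one. Its law is isometry invariant, and it is stealthy by (5.3).

We turn to clustering. Let $f$ be Lipschitz and supported in $B(0,s)$, and put $X=n_\Lambda(f(\cdot-x))$. Let $X'$ be its value after resampling outside $B(x,r)$, where $r\ge6(s+M)$.

With probability at least $1-Ce^{-cr}$, the two pairs $(\Lambda_0,V_0)$ agree in $B(x,r/3)$. On this event, Lemma 5.2 with $\varepsilon=0$ gives
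$$|u-u'|\le Ce^{-\omega(r/6R)}\le Ce^{-\omega(r)/6R}\qquad\text{in }B(x,r/6).$$
Only the boundedly many points of $\Lambda_0$ in $B(x,s+M)$ contribute to $X$ and $X'$. So on the same event, $|X-X'|\le Ce^{-\omega(r)/6R}$.

Both variables are bounded, and $\omega(r)\le\omega(1)r$ for $r\ge1$. Therefore
$$\mathbb E\,\big|X-\mathbb E[X\mid\mathcal P\text{ in }B(x,r)]\big|\le\mathbb E|X-X'|\le Ce^{-c\omega(r)}, \tag{6.1}$$
where $c$ does not depend on $f$. After increasing $C$, this holds for all $r>0$.

In (2.1), replace each $X_i$ by its conditional expectation given $\mathcal P$ in $B(x_i,r/2)$. By (6.1) and boundedness, the error is $O(e^{-c\omega(r)})$. After the replacement the two groups of factors are independent. This proves (2.1).

Finally, for real $f\in C_c^\infty$ consider
$$C_f(x)=\operatorname{Cov}\big(n_\Lambda(f),\,n_\Lambda(f(\cdot-x))\big).$$
This is the Fourier transform of the finite measure $|\widehat f|^2\rho_\Lambda$, and it decays faster than every power of $|x|$. So that measure has a $C^\infty$ density $h_f$. On any given ball, $\widehat f$ can be chosen to have no zeros. Hence $\rho_\Lambda$ has a $C^\infty$ density.

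**(b) ⇒ (a).** A clustering process is mixing, so $d\ge2$ by Remark 2.2. Suppose that the integral in (a) diverges. We use Levinson's theorem [10, Ch. VII]:

> Let $\Omega$ be increasing, with $\int_1^\infty\Omega(t)t^{-2}dt=\infty$. If $g\in L^1(\mathbb R)$ satisfies $|g(t)|\le Ce^{-\Omega(|t|)}$ and $\widehat g$ vanishes on an interval, then $g=0$.

Define $C_f$ and $h_f$ as above. For a unit vector $e$ put
$$g(t)=\int_{e^\perp}C_f(te+y)\,dy .$$
By (2.1),
$$|C_f(te+y)|\le Ce^{-c\omega(|t|)/2}\,e^{-c\omega(|y|)/2},$$
so $|g(t)|\le Ce^{-c\omega(|t|)/2}$. Also $\widehat g(s)=h_f(se)$, which vanishes for small $|s|$ because of the gap. Levinson's theorem shows that $h_f$ vanishes on the whole line $\mathbb Re$.

Since $e$ is arbitrary, $\operatorname{Var}n_\Lambda(f)=0$ for every $f\in C_c^\infty$. Then $n_\Lambda$ is almost surely a positive multiple of Lebesgue measure, which is impossible. ∎

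### 6.2. Prescribed exponents

**Theorem 6.2.** *Let $d\ge2$ and $\alpha>2$. There is a mixing Delone process in $\mathbb R^d$, of intensity one and with isometry-invariant law, such that $d\rho_\Lambda(\xi)=|\xi|^\alpha\,d\xi$ in a neighborhood of the origin.*

*Proof.* Let $\phi\in C_c^\infty$ be real, radial and equal to one on $B(0,1)$. Define a real vector kernel $k$ by
$$\widehat k(\xi)=\frac{1}{2\pi i}\,\xi\,|\xi|^{\alpha/2-2}\phi(\xi).$$
It commutes with orthogonal maps. Near the origin, $\widehat k$ is homogeneous of degree $\tau=\alpha/2-1>0$. A dyadic decomposition of $\widehat k$ therefore gives $|k(x)|\le C(1+|x|)^{-d-\tau}$.

Give the points of $\Lambda_0$ independent fair signs $\epsilon_z$, generating the signs in the cluster $Z_p$ from unused labels of $p$. Put
$$U(x)=\sum_{z\in\Lambda_0}\epsilon_z\,k(x-z).$$
This field has a non-random bound, and the law of $(\Lambda_0,V_0,U)$ is isometry invariant. Apply Proposition 5.1 with $\omega(r)=\sqrt r$, and let $\Lambda=\Lambda_0^u$. As before, $\Lambda$ is Delone and isometry invariant, with intensity one.

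For $\widehat f$ supported in $B(0,1/R)$, formula (5.3) reads
$$n_\Lambda(f)-\int f=\sum_{z\in\Lambda_0}\epsilon_z\,g(z),\qquad\widehat g(\xi)=|\xi|^{\alpha/2}\widehat f(\xi).$$
The right-hand side has variance $\int|g|^2=\int|\widehat f|^2|\xi|^\alpha\,d\xi$. This identifies $\rho_\Lambda$ in $B(0,1/R)$.

To prove mixing, resample outside $B(x,r)$. With probability at least $1-Ce^{-cr}$, the pair $(\Lambda_0,V_0)$ and the signs are unchanged in $B(x,r/3)$. In that case $U$ changes by at most $Cr^{-\tau}$ in $B(x,r/6)$. Lemma 5.2, with $B=B(x,r/6)$ and $\varepsilon=Cr^{-\tau}$, now gives (6.1) with right-hand side $Cr^{-\tau}$. Hence (2.1) holds with this right-hand side, and $\Lambda$ is mixing. ∎

## Appendix A. The kernel

The following is Ingham's construction [9], in the form we need.

**Lemma A.1.** *If a weight $\omega$ satisfies (1.1), there is a real radial Schwartz function $\psi$ such that $\widehat\psi=1$ on $B(0,1)$ and $|\nabla^j\psi(x)|\le C_je^{-2\omega(|x|)}$ for every $j\ge0$.*

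*Proof.* For $l\ge1$ define $r_l$ by $2\omega(r_l)=l$, and put $t_l=e/r_l$. Then
$$\sum_lt_l=e\int_0^\infty\lfloor2\omega(r)\rfloor\,r^{-2}\,dr<\infty .$$
So
$$g(z)=\prod_l\frac{\sin(t_lz)}{t_lz}$$
is entire. At $z=x+iy$, its $l$-th factor is at most $e^{t_l|y|}\min\{1,(t_l|x|)^{-1}\}$ in modulus. The minimum is at most $1/e$ when $r_l\le|x|$. Consequently,
$$|g(x+iy)|\le Ce^{-2\omega(|x|)}\qquad\text{for }|y|\le1 .$$

The function $G(x)=\prod_{i\le d}g(x_i)$ is the inverse Fourier transform of a probability measure. This measure is an infinite convolution of uniform measures on cubes with summable sides, so it is supported in some ball $B(0,s)$. Let $h$ be the inverse Fourier transform of the indicator of $B(0,s+1)$. Then $\widehat{Gh}=1$ on $B(0,1)$.

On the set $\{\max_i|\operatorname{Im}z_i|\le1\}$ the entire function $h$ is bounded. Subadditivity of $\omega$ then gives $|Gh(z)|\le Ce^{-2\omega(|\operatorname{Re}z|)}$ there. Cauchy's inequalities yield the same bound for each derivative on $\mathbb R^d$. We take $\psi$ to be the average of $Gh$ over the orthogonal group. ∎

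## References

[1] M. Aizenman, S. Goldstein, J. L. Lebowitz, Bounded fluctuations and translation symmetry breaking in one-dimensional particle systems. J. Stat. Phys. **103** (2001), 601–618.

[2] O. Angel, G. Ray, Y. Spinka, Uniform even subgraphs and graphical representations of Ising as factors of i.i.d. Electron. J. Probab. **29** (2024).

[3] R. D. Batten, F. H. Stillinger, S. Torquato, Classical disordered ground states: super-ideal gases and stealth and equi-luminous materials. J. Appl. Phys. **104** (2008), 033504.

[4] A. Bondarenko, D. Radchenko, M. Viazovska, Optimal asymptotic bounds for spherical designs. Ann. of Math. **178** (2013), 443–452.

[5] T. A. DeGrand, D. Toussaint, Topological excitations and Monte Carlo simulation of Abelian gauge theory. Phys. Rev. D **22** (1980), 2478.

[6] M. Florescu, S. Torquato, P. J. Steinhardt, Designer disordered materials with large, complete photonic band gaps. Proc. Natl. Acad. Sci. USA **106** (2009), 20658–20663.

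[7] A. Gabrielli, M. Joyce, S. Torquato, Tilings of space and superhomogeneous point processes. Phys. Rev. E **77** (2008), 031125.

[8] S. Ghosh, J. L. Lebowitz, Generalized stealthy hyperuniform processes: maximal rigidity and the bounded holes conjecture. Comm. Math. Phys. **363** (2018), 97–110.

[9] A. E. Ingham, A note on Fourier transforms. J. London Math. Soc. **9** (1934), 29–32.

[10] P. Koosis, The logarithmic integral I. Cambridge University Press, 1988.

[11] P. Kurasov, P. Sarnak, Stable polynomials and crystalline measures. J. Math. Phys. **61** (2020), 083501.

[12] R. Lachièze-Rey, Hyperuniform random measures, transport and rigidity. Lecture notes, 2025.

[13] M. Laczkovich, Uniformly spread discrete sets in $\mathbb R^d$. J. London Math. Soc. **46** (1992), 39–57.

[14] L. Lotz, M. A. Klatt, Persistence of asymptotic variance under transport: from hyperfluctuation to stealthy hyperuniformity. arXiv:2605.22803 (2026).

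[15] M. Luby, A simple parallel algorithm for the maximal independent set problem. SIAM J. Comput. **15** (1986), 1036–1053.

[16] A. S. Marks, S. T. Unger, Borel circle squaring. Ann. of Math. **186** (2017), 581–605.

[17] M. Sodin, B. Tsirelson, Uniformly spread measures and vector fields. J. Math. Sci. **165** (2010), 491–497.

[18] M. Sodin, A. Wennman, O. Yakir, The random Weierstrass zeta function I. Existence, uniqueness, fluctuations. J. Stat. Phys. **190** (2023).

[19] A. Sütő, Crystalline ground states for classical particles. Phys. Rev. Lett. **95** (2005), 265501.

[20] S. Torquato, G. Zhang, F. H. Stillinger, Ensemble theory for stealthy hyperuniform disordered ground states. Phys. Rev. X **5** (2015), 021020.

[21] O. U. Uche, F. H. Stillinger, S. Torquato, Constraints on collective density variables: two dimensions. Phys. Rev. E **70** (2004), 046122.

[22] H. Whitney, Geometric integration theory. Princeton University Press, 1957.

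[23] G. Zhang, F. H. Stillinger, S. Torquato, Ground states of stealthy hyperuniform potentials. II. Stacked-slider phases. Phys. Rev. E **92** (2015), 022120.
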